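\documentclass[a4paper,11pt]{article}
\usepackage{a4wide}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tp}{top}
\makeatletter\def\blfootnote{\xdef\@thefnmark{}\@footnotetext}\makeatother
\allowdisplaybreaks
\title{\bf The Sobolev dimension of typical Bernoulli convolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\blfootnote{{\bf keywords:} Bernoulli convolution, Sobolev dimension, transversality, geometric progression, large deviations}

\begin{abstract}
Peres and Schlag proved that the Bernoulli convolution $\nu_\lambda$ has Sobolev dimension at least $\log 2/\log(1/\lambda)$ for almost all $\lambda$ in the interval of transversality, which ends near $0.668$. We prove this inequality for almost all $\lambda\in(1/2,1)$. We also determine when it is sharp: equality holds for almost all $\lambda<2/e$ and for almost no $\lambda>2/e$.
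\end{abstract}

\section{Introduction and statement of results}

For $\lambda\in(0,1)$ the \emph{Bernoulli convolution} $\nu_\lambda$ is the distribution of the random series $\sum_{j\ge0}\pm\lambda^j$ with independent fair signs. Its Fourier transform is
$$
\hat\nu_\lambda(t)=\prod_{j=0}^\infty\cos(t\lambda^j).
$$
The smoothness of $\nu_\lambda$ is measured by its \emph{Sobolev dimension}
$$
\dim_S\nu_\lambda=\sup\left\{s:~\int_1^\infty|\hat\nu_\lambda(t)|^2\,t^{s-1}\,dt<\infty\right\}.
$$
If $\dim_S\nu_\lambda>1+2s$ for some $s\ge0$, then $\nu_\lambda$ has a density in the Sobolev space $H^s(\R)$. For $\lambda<1/2$ the measure lives on a Cantor set, and its Sobolev dimension is the similarity dimension $\log2/\log(1/\lambda)$. We are concerned with $\lambda>1/2$. A survey of the classical theory is given in~\cite{pss}.\\

Erd\H os~\cite{e1,e2} showed that $\nu_\lambda$ is singular when $1/\lambda$ is a Pisot number, and that for every $k$ it has a $C^k$ density for almost all $\lambda$ sufficiently close to $1$. Solomyak~\cite{sol} proved that there is a density in $L^2$ for almost all $\lambda\in(1/2,1)$. Peres and Schlag~\cite{ps} made this quantitative by proving
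\begin{equation}\label{main}
\dim_S\nu_\lambda\ge\frac{\log2}{\log(1/\lambda)}
\end{equation}
for almost all $\lambda$ in any \emph{interval of transversality}, that is, an interval in which no nonzero power series with coefficients $0,\pm1$ has a double zero. By a result of Shmerkin and Solomyak~\cite{ss1}, $[1/2,0.668]$ is such an interval. They also showed that double zeros appear just beyond it, and every point of $[2^{-1/2},1)$ is a double zero. For larger $\lambda$, Peres and Schlag obtained weaker estimates by omitting terms of the series.\\

Later methods avoid transversality. Building on the work of Hochman~\cite{hoch}, Shmerkin~\cite{sh1,sh2} and Shmerkin and Solomyak~\cite{ss2} showed that outside a set of parameters of dimension zero the density exists, lies in $L^q$ for all finite $q$, and has fractional derivatives of some positive order. Varj\'u~\cite{var} proved that $\nu_\lambda$ has Hausdorff dimension $1$ for all transcendental $\lambda>1/2$. For recent work on absolute continuity and integrability at individual parameters see~\cite{cfmz,kk,oai}, and for models with random contraction ratios see~\cite{bktz,psis}. These results do not give the order of smoothness in~\eqref{main}. As far as I know, the question whether~\eqref{main} holds almost everywhere beyond the interval of transversality has remained open. The following theorem answers it.

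\begin{theorem}\label{th1}
Inequality~\eqref{main} holds for almost all $\lambda\in(1/2,1)$. For almost all $\lambda\in(2/e,1)$ it is strict.
\end{theorem}

Together with the Sobolev embedding theorem this gives the following.

\begin{corollary}
For almost all $\lambda\in(1/2,1)$ the density of $\nu_\lambda$ belongs to $H^s(\R)$ whenever $2\lambda^{1+2s}>1$. In particular it is of class $C^k$ for almost all $\lambda>2^{-1/(2k+2)}$.
\end{corollary}

Below $2/e=0.7357\ldots$ the estimate cannot be improved.

\begin{theorem}\label{th2}
For almost all $\lambda\in(1/2,2/e)$ we have
$$
\dim_S\nu_\lambda=\frac{\log2}{\log(1/\lambda)}.
$$
\end{theorem}

There are exceptional parameters on both sides. The Sobolev dimension is at most $1$ when $1/\lambda$ is a Pisot number, and it is $4$ instead of $2$ for $\lambda=2^{-1/2}$. We do not determine its typical value for $\lambda>2/e$.\\

The number $2/e$ has a heuristic explanation. With $\theta=1/\lambda$, we have to integrate $\prod_{k<n}\cos^2\pi\xi\theta^k$ over $\xi$. If the numbers $\xi\theta^k$ were independent modulo $1$, the integral would be of order $2^{-n}$, and it would mainly come from a set of measure about $(2/e)^n$. But the integrand takes only about $\theta^n$ essentially different values, so one expects this set to be empty when $\theta<e/2$. This is the freezing transition of Derrida's random energy model~\cite{der}.\\

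Thus we need large deviation estimates with exact exponents for geometric progressions modulo $1$. They are obtained in two stages.
\begin{itemize}
\item We first show that the bound for independent variables is valid for weights which never exceed a certain multiple of their mean. This is a counterpart, on the Fourier side, of the theorems of Hochman~\cite{hoch} and Shmerkin~\cite{sh2}. The role of exponential separation is taken from~\cite{hoch}, and entropies of Gaussian perturbations were used for Bernoulli convolutions in~\cite{bv}. In place of an inverse theorem we use the tail $\sigma$-algebra of a stationary sequence.
\item The first stage suffices for $\lambda\le2^{-1/2}$. For larger $\lambda$ it does not control long stretches in which $\xi\theta^k$ is unusually close to an integer. If many nearby progressions share such a stretch, then their differences are close to integers as well; this is the averaging argument behind the Johnson bound in coding theory~\cite{john}. The differences have the form $(u+wk)\theta^k$, and we exclude them for almost all $\theta$ by the same method in one more dimension.
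\end{itemize}

The sections have the following contents.
\begin{itemize}
\item Section~\ref{pre} contains the notation and some elementary estimates.
\item In Sections~\ref{ent} and~\ref{expi} we prove an entropy inequality and deduce from it the exponential inequality of the first stage.
\item Section~\ref{ld} states the large deviation estimate for typical $\theta$ and reduces it to a counting problem, which is solved in Section~\ref{small}.
\item In Section~\ref{diff} we apply this estimate to the sequences $(u+wk)\theta^k$.
\item Theorems~\ref{th1} and~\ref{th2} are proved in Sections~\ref{p1} and~\ref{p2}.
\end{itemize}

\section{Preliminaries}\label{pre}

We write $\theta=1/\lambda\in(1,2)$, $\chi=\log\theta$ and $\chi_*=1-\log2=0.30685\ldots$, so that $\lambda<2/e$ means $\chi>\chi_*$. Let $\T=\R/\Z$, and let $\|y\|$ be the distance from $y$ to the nearest integer. Set
$$
Z_n(\theta,p)=\int_{1/4}^{1/2}\prod_{k=0}^{n-1}|\cos\pi\xi\theta^k|^p\,d\xi.
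$$
The intervals $\pi\theta^{n-1}[1/4,1/2]$ cover a half-line with bounded overlap, and $\prod_{j\ge1}\cos\pi\xi\lambda^j$ is bounded away from zero for $\xi\in[1/4,1/2]$. Hence
\begin{equation}\label{dimz}
\dim_S\nu_\lambda=\liminf_{n\to\infty}\frac{-\log Z_n(\theta,2)}{n\chi}.
\end{equation}

Let $V_N=V_N(\theta)$ be the space of sequences $v=(P(k)\theta^k)_{k\in\Z}$, where $P$ is a real polynomial of degree less than $N$. We write $|v|$ for the Euclidean norm of the coefficient vector of $P$, and $\tp v$ for the coefficient of $k^{N-1}$. The norm $|v|$ is equivalent to $\max_{0\le k<N}|v_k|$, uniformly in $\theta$. The shift $(Sv)_k=v_{k+1}$ acts on $V_N$ as a single Jordan block with eigenvalue $\theta$, and $\|S^{\pm k}\|\le Ck^N\theta^{\pm k}$ for $k\ge1$. Real sequences are reduced modulo $1$ without comment when they are added to elements of $\T^\Z$ or inserted into periodic functions.\\

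Let $\D$ be the set of those $\theta$ which have the following property: for every $D$ there is a $C$ such that $|Q(\theta)|\ge e^{-CL}$ for all $L\ge1$ and all nonzero integer polynomials $Q$ of degree less than $L$ with coefficients bounded by $D$. The following fact is well known (compare~\cite{hoch}).

\begin{lemma}\label{sep}
Almost all $\theta\in(1,2)$ belong to $\D$.
\end{lemma}

\emph{Proof of Lemma~\ref{sep}:}~Let $\theta\ge\theta_0>1$. The polynomial $Q^*(z)=z^{\deg Q}Q(1/z)$ satisfies $|Q^*(0)|\ge1$ and $|Q^*(z)|\le D/(1-|z|)$. By Jensen's formula and Harnack's inequality, $|Q^*(z)|\ge c\prod_i|z-z_i|$ for $|z|\le1/\theta_0$, with at most $r$ factors, where $c>0$ and $r$ depend only on $D$ and $\theta_0$. So $|Q(\theta)|<e^{-CL}$ holds on a set of measure $O(e^{-CL/r})$. There are at most $(2D+1)^L$ polynomials. For large $C$, the Borel--Cantelli lemma gives the required bound for almost all $\theta$ and all large $L$. For transcendental $\theta$ the remaining $L$ are covered by increasing $C$.\\

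We will use the functions
$$
\psi_1(y)=-\log\cos\pi\|y\|,\qquad\psi_2(y)=-2\log\cos\frac{\pi\|y\|}2,\qquad\psi_3(y)=\frac{\pi^2\|y\|^2}8.
$$

\begin{lemma}\label{pairs}
If $y,y'$ are independent and identically distributed in $\T$, then
$$
\E\psi_2(y-y')\le\E\psi_1(y)\qquad\textrm{and}\qquad\E\psi_3(y-y')\le\E\psi_2(y).
$$
Furthermore, for $q>0$,
$$
\int_\T e^{-q\psi_2}\le\frac2{\sqrt{\pi(q+1/4)}}\qquad\textrm{and}\qquad\int_\T e^{-32\psi_3}\le\frac1{\sqrt{4\pi}}.
$$
\end{lemma}

\emph{Proof of Lemma~\ref{pairs}:}~Represent $y,y'$ in $[-1/2,1/2)$. The operator $f\mapsto f(y)-f(y')$ has norm at most $\sqrt2$ on $L^2$ and at most $2$ on $L^\infty$. By the Riesz--Thorin theorem, $\E|y-y'|^r\le2^{r-1}\E|y|^r$ for $r\ge2$. The first two inequalities follow, since $-\log\cos t=t^2/2+\cdots$ is a power series in $t^2$ with positive coefficients. The first integral is at most
$$
\frac4\pi\int_0^{\pi/2}\cos^{2q}t\,dt=\frac{2\,\Gamma(q+1/2)}{\sqrt\pi\,\Gamma(q+1)},
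$$
and $\Gamma(q+1)/\Gamma(q+1/2)\ge\sqrt{q+1/4}$ by~\cite{wat}. The second is bounded by a Gaussian integral.

\begin{lemma}\label{calc}
Let $\Lambda(p)=-\log\int_0^1|\cos\pi y|^p\,dy$. For every $\chi\in(0,\chi_*)$ there is a rational $p\in(0,2)$ such that
\begin{align}
\Lambda(p)-\chi&>\tfrac p2(\log2-\chi),\label{c1}\\
\Lambda(p)-2\chi&<p\min\{0.0398,\chi/4\},\label{c2}\\
\Lambda(p)-\chi&<\Lambda(p/2).\label{c3}
\end{align}
\end{lemma}

\emph{Proof of Lemma~\ref{calc}:}~In this proof all integrals are taken over $[1,2]\cup[3,4]\cup\cdots$. The product formula for the Gamma function gives
$$
\Lambda(p)=\sum_{k\ge1}(-1)^{k+1}\log\Big(1+\frac pk\Big)=\int\frac{p\,dt}{t(t+p)}.
$$
In particular $\Lambda(2)=\Lambda'(0)=\log2$ and $\Lambda'(2)=\log2-1/2$. Inequality~\eqref{c1} is equivalent to $\chi<u(p)$, where
$$
u(p)=\frac{2\Lambda(p)-p\log2}{2-p}=\int\frac{2p\,dt}{t(t+2)(t+p)}.
$$
This function increases strictly from $0$ to $\Lambda(2)-2\Lambda'(2)=\chi_*$. It therefore suffices to prove~\eqref{c2} and~\eqref{c3} when $\chi=u(p)$, and then to increase $p$ slightly. Set
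$$
a(p)=\frac{\Lambda(p)-2u(p)}p=\int\frac{(t-2)\,dt}{t(t+2)(t+p)}=\int\frac{p\,(2-t)\,dt}{t^2(t+2)(t+p)},
$$
where the last step uses $a(0)=0$. Since $(t+2)/(t+p)$ decreases in $t$,
$$
a'(p)=\int\frac{(2-t)\,dt}{t(t+2)(t+p)^2}\ge\frac{16}{(2+p)^2}\int\frac{(2-t)\,dt}{t(t+2)^3}=\frac{16}{(2+p)^2}\Big(\frac{\chi_*}4+\frac34-\frac{\pi^2}{12}\Big)>0.
$$
Thus $a(p)\le a(2)=\frac32\log2-1=0.03972\ldots$. Since $t/(t+p)$ increases in $t$,
$$
\frac{u(p)}4-a(p)=\frac p2\int\frac{(3t-4)\,dt}{t^2(t+2)(t+p)}\ge\frac{2p}{4+3p}\int\frac{(3t-4)\,dt}{t^3(t+2)}=\frac{2p}{4+3p}\Big(\frac{5\log2}4-\frac{\pi^2}{12}\Big)>0.
$$
This proves~\eqref{c2}. Finally,
$$
2\Lambda(p/2)-\Lambda(p)=\frac{p^2}2\int\frac{dt}{t(t+p/2)(t+p)}>\frac{p\,u(p)}4>p\,a(p)=\Lambda(p)-2u(p),
$$
which is~\eqref{c3}.

\section{Entropy inequality}\label{ent}

In this section and the next, $N,\ell\ge1$ are fixed and $T=S^\ell$. We regard $y\in\T^\Z$ as a sequence of \emph{letters} $y[j]=(y_{j\ell},\dots,y_{j\ell+\ell-1})$, and write $y[W]=(y[j])_{j\in W}$. The symbols $H$ and $I$ denote differential entropy and mutual information (see~\cite{gray}). On a torus, entropy is taken with respect to Haar probability measure, so that $H\le0$.

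Let $\gamma_a$, $a\in\Z$, be independent standard Gaussian vectors in $V_N$, independent of everything else, and set
$$
U_a=\sum_{b\ge a}T^{-b}\gamma_b.
$$
Then $I(\gamma_0;U_0)=H(U_0)-H(U_1)=\log\det T=N\ell\chi$.

\begin{lemma}\label{entropy}
Let $\theta\in\D$. Let $Y=Y'+Y''$ be a sum of two independent random elements of $\T^\Z$. Assume that the law of $Y'$ is $T$-invariant, and that the coordinates of $Y''$ are independent with a common density which is a trigonometric polynomial. If $F:\T^\ell\to(0,1]$ is continuous and $\int F\le\theta^{-N\ell}$, then
$$
I(\gamma_0;Y+U_0)\ge N\ell\chi+\E\log F(Y[0]).
$$
\end{lemma}

\emph{Proof of Lemma~\ref{entropy}:}~Let $\mathcal T=\bigcap_t\sigma(Y[j]:j\ge t)$, and let $\mu_\omega$ be the conditional law of $Y$ given $\mathcal T$. Almost surely $\mu_{T\omega}=T\mu_\omega$, and by the reverse martingale theorem $\mu_\omega$ is trivial on $\mathcal T$. A subscript $\omega$ indicates that $Y$ is given the law $\mu_\omega$.

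Let $W=\{1,\dots,L\}$. Because of the summand $Y''$, the differential entropy rate of $Y$ is finite. Hence $I(Y[W];\mathcal T)\le I(Y[W];(Y[j])_{j>L})=o(L)$. We have
\begin{equation}\label{tele}
I(\gamma_a;(Y+U_a)[W])=H((Y+U_a)[W])-H((Y+U_{a+1})[W]),
\end{equation}
and by stationarity this is at most $I(\gamma_0;Y+U_0)$. We sum over $a\in W$ and then condition on $\mathcal T$, which changes the two remaining entropies by $o(L)$. This gives
\begin{equation}\label{delta}
L\,I(\gamma_0;Y+U_0)\ge\E\Delta_L-o(L),
\end{equation}
where
$$
\Delta_L(\omega)=H_\omega((Y+U_1)[W])-H_\omega((Y+U_{L+1})[W])=\sum_{a\in W}I_\omega(\gamma_a;(Y+U_a)[W]).
$$

For a signed measure $\sigma$ on $\T^\Z$, let $\|\sigma\|_*$ be the limit, as $t\to\infty$, of the total variation norm of its marginal on the letters $j\ge t$. For $1\le i\le N$ set
$$
G_i(\omega)=\{v\in V_i:~\|\mu_\omega*g*(\delta_v-\delta_0)\|_*=0\textrm{ for all }g\in L^1(V_i)\}.
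$$
This is a closed subgroup of $V_i$. It depends measurably on $\omega$, since $L^1$ is separable, and $G_i(T\omega)=TG_i(\omega)$.

Let $G$ be any closed subgroup of $V_i$, and let $j$ be the dimension of its identity component $G^0$. Then $T^nG\to V_j$ in the Chabauty topology. Indeed, the Pl\"ucker coordinates of $T^nG^0$ are proportional to polynomials in $n$. So $T^nG^0$ converges to a $T$-invariant subspace, which can only be $V_j$. The other components escape to infinity, since $\|T^{-n}\|\to0$. As the law of $G_i$ is $T$-invariant, it follows that $G_i\in\{V_0,\dots,V_i\}$ almost surely.\\

We claim that, for almost every $\omega$,
\begin{equation}\label{claim}
\textrm{if $v\in V_i$ is random and both $Y$ and $Y+v$ have law $\mu_\omega$, then $v\in G_i(\omega)$ a.s.}
\end{equation}
Here $v$ may depend on $Y$. Let $v_0\in V_i\setminus G_i(\omega)$. Then there is a real $g\in L^1(V_i)$, and for each $t$ there is a function $f_t$ of the letters $j\ge t$ with $|f_t|\le1$, such that $\phi_t(y)=\int f_t(y+u)g(u)\,du$ satisfies
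$$
\E_\omega\phi_t(Y+v_0)-\E_\omega\phi_t(Y)\ge2.
$$
Translation is continuous in $L^1$. So $v_0$ has a neighborhood $O$ such that $|\phi_t(y+u)-\phi_t(y+v_0)|\le1$ for all $u\in O$, all $y$ and all $t$. Let $B$ be the event $v\in O$. Tail triviality, applied once to $Y+v$ and once to $Y$, gives
$$
\E\big(1_B\phi_t(Y+v)\big)=\p(B)\E_\omega\phi_t(Y)+o(1),\qquad\E\big(1_B\phi_t(Y+v_0)\big)=\p(B)\E_\omega\phi_t(Y+v_0)+o(1)
$$
as $t\to\infty$. Hence $2\p(B)\le\p(B)$, so $\p(B)=0$. This proves~\eqref{claim}.\\

Let $\A_i$ be the invariant event $G_i=V_i$, and let $\A=\A_1\cup\dots\cup\A_N$. Suppose first that $\omega\notin\A$. Take two copies $(Y,U_0)$ and $(\tilde Y,\tilde U_0)$ which have the same sum in $\T^\Z$ and are conditionally independent given this sum. Applying~\eqref{claim} to $v=U_0-\tilde U_0$ for $i=N,N-1,\dots,1$ in turn, we get $v=0$. So $U_0$ is a function of $Y+U_0$, and $I_\omega(\gamma_0;Y+U_0)=N\ell\chi$. This information is the increasing limit of the information in the letters $|j|\le r$. By stationarity and the second expression for $\Delta_L$ we obtain
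\begin{equation}\label{off}
\liminf_{L\to\infty}L^{-1}\E(1_{\A^c}\Delta_L)\ge N\ell\chi\,\p(\A^c).
\end{equation}

Next we show that, for each $i$,
\begin{equation}\label{full}
\E\big(1_{\A_i}H_\omega((Y+U_1)[W])\big)\ge-o(L).
\end{equation}
In the proof of~\eqref{full} we replace each $\gamma_a$ by its orthogonal projection to $V_i$. This removes an independent summand from $U_1$, and so can only decrease the entropy. Set
$$
\iota_t(\omega)=I_\omega\big(\gamma_0;((Y+U_0)[j])_{j\ge t}\big)\le N\ell\chi.
$$
Let $\omega\in\A_i$. Given $\gamma_0$, the law of $Y+U_0$ is $\mu_\omega*g*\delta_{\gamma_0}$, where $g$ is the density of $U_1$. By the definition of $G_i$, the joint law of the two variables in $\iota_t$ therefore approaches the product of its marginals in total variation. The corresponding densities $p_t$ form a reverse martingale. Since $\iota_0$ is finite, Jensen's inequality shows that the functions $p_t\log p_t$ are uniformly integrable. Hence $\iota_t(\omega)\to0$.

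By~\eqref{tele}, stationarity and bounded convergence, we get for every fixed integer $C\ge1$
$$
\E\Big(1_{\A_i}\big(H_\omega((Y+U_{-CL})[W])-H_\omega((Y+U_1)[W])\big)\Big)\le\sum_{t=1}^{CL+1}\E(1_{\A_i}\iota_t)=o(L).
$$
Let $D$ be the degree of the density in the statement of the lemma. Under $\mu_\omega$, the density of $(Y+U_{-CL})[W]$ is a trigonometric polynomial with at most $(2D+1)^{\ell L}$ terms. Its coefficient at the frequency $(q_k)$ has modulus at most
$$
\exp\Big(-2\pi^2\theta^{2C\ell L}\Big(\sum_kq_k\theta^k\Big)^2\Big),
$$
as one sees by averaging over the $V_1$-component of $\gamma_{-CL}$. Since $\theta\in\D$, for large $C$ this density tends to $1$ uniformly as $L\to\infty$. So its entropy tends to $0$, and~\eqref{full} follows.\\

Finally, any random element $y$ of $\T^\ell$ satisfies
$$
-H(y)\ge\E\log F(y)-\log{\textstyle\int}F\ge N\ell\chi+\E\log F(y).
$$
We apply this to the letters of $Y+U_{L+1}$, noting that $U_{L+1}[j]\to0$ in probability as $L-j\to\infty$. By subadditivity of entropy and~\eqref{full},
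$$
\liminf_{L\to\infty}L^{-1}\E(1_\A\Delta_L)\ge\E\big(1_\A(N\ell\chi+\log F(Y[0]))\big).
$$
Together with~\eqref{delta}, \eqref{off} and $\log F\le0$, this proves Lemma~\ref{entropy}.

\section{Exponential inequality}\label{expi}

\begin{lemma}\label{count}
Let $K\subset\D$ be compact. Let $F:\T^\ell\to[0,1]$ be Riemann integrable, with $\int F\le\theta^{-N\ell}$ for all $\theta\in K$. Then for every $\ve>0$ there is a $C$ such that
$$
\sum_{v\in\mathcal E}\prod_{j=0}^{m-1}F((y+v)[j])\le Ce^{\ve m}
$$
for all $\theta\in K$, $y\in\T^\Z$ and $m\ge1$, and all subsets $\mathcal E$ of the unit ball of $V_N(\theta)$ for which $T^m\mathcal E$ is $1$-separated.
\end{lemma}

Since $y$ is arbitrary, the radius of the ball and the separation may be replaced by any other fixed positive numbers.\\

\emph{Proof of Lemma~\ref{count}:}~We may assume that $F$ is continuous and positive, since $F\le e^{\ve/2}F_1$ for some such function $F_1$ which also satisfies the hypotheses. For fixed $m$ the sum is bounded. So if the lemma is false, there is a sequence of data, with $m\to\infty$ and $\theta_m\to\theta\in K$, for which the sum exceeds $e^{\ve m}$.

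Choose $v\in\mathcal E$ at random, with probability proportional to its term in the sum. Its Shannon entropy $H_0(v)$ satisfies
$$
H_0(v)+\sum_{j<m}\E\log F((y+v)[j])\ge\ve m.
$$
A Gaussian perturbation of a point in a $1$-separated set determines this point up to bounded conditional entropy. Hence $H(v+U_m)\ge H_0(v)-mN\ell\log\theta_m-O(1)$. Also $H(v+U_0)\le O(1)$. Consequently
\begin{equation}\label{sum}
\sum_{a=0}^{m-1}I(\gamma_a;v+U_a)=H(v+U_0)-H(v+U_m)\le m(N\ell\log\theta_m-\ve)+\sum_{j<m}\E\log F((y+v)[j])+O(1).
\end{equation}

Let $Y'_m=T^a(y+v)$, where $a$ is independent and uniform in $\{0,\dots,m-1\}$. Along a subsequence, $Y'_m$ converges in law to some $Y'$ whose law is $T$-invariant. Let $Y''$ be as in Lemma~\ref{entropy}, with a Fej\'er kernel as density. We take its order so high that $Y=Y'+Y''$ satisfies $\E\log F(Y[0])\ge\E\log F(Y'[0])-\ve/2$.

By conditioning on $a$ and the data processing inequality, $m\,I(\gamma_0;Y'_m+Y''+U_0)$ is at most the left-hand side of~\eqref{sum}. Here $U_0$ is formed with $\theta_m$, and $\gamma_0$ is identified with its coefficient vector. Mutual information is lower semicontinuous under convergence in law. Therefore
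$$
I(\gamma_0;Y+U_0)\le N\ell\chi+\E\log F(Y[0])-\ve/2,
$$
in contradiction to Lemma~\ref{entropy}. This proves Lemma~\ref{count}.

\section{Large deviations for typical ratios}\label{ld}

A \emph{cost} is a continuous function $\psi:\T\to[0,\infty]$. Given $\ell$, we divide the integers into the blocks $[j\ell,(j+1)\ell)$, and write $\psi(x[j])$ for the sum of $\psi(x_k)$ over the $j$-th block.

We say that $\theta$ has \emph{property} $P_N(\psi,c,\delta)$ if the following holds. For every sufficiently large $\ell$ there is a $\rho>0$ such that, for all sufficiently large multiples $n$ of $\ell$,
\begin{equation}\label{prop}
\sum_{0\le j<n/\ell}\min\{\psi(v[j]),c\ell\}\ge\delta n\qquad\textrm{for all $v\in V_N(\theta)$ with $|v|\le e^{\rho n}$ and $|\tp v|\ge\tfrac14$}.
\end{equation}
The property is preserved if $c$ is increased, or if $\psi,c,\delta$ are multiplied by the same positive number.

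\begin{lemma}\label{boot}
Let $N\in\{2,3,4\}$. Let $\psi$ be a cost, and let $\Lambda>0$ satisfy $\int e^{-\psi}\le e^{-\Lambda}$. Let $\psi^*$ be a finite cost such that $\E\psi^*(y-y')\le\E\psi(y)$ for all independent, identically distributed $y,y'$. Set
$$
\kappa=\Lambda-N\chi,\qquad c=\kappa+\chi.
$$
Let $\Omega$ be the set of those $\theta$ which satisfy one of the following conditions.
\begin{itemize}
\item[(a)] $\kappa\le0$.
\item[(b)] $N=2$, $0<\kappa\le\chi$, $\int e^{-\psi/2}\le e^{-c}$, and $P_2(\psi^*,c,\delta)$ holds for some $\delta>\kappa$.
\item[(c)] $N=3$, $0<12\kappa\le c$, and $P_3(\psi^*,c,\delta)$ holds for some $\delta>3\kappa$.
\end{itemize}
Set $A=2\Lambda$ if $N=2$, and $A=\Lambda$ otherwise. Then almost every $\theta\in\Omega$ has property $P_{N-1}(\psi,A,\delta')$ for all $\delta'<c$. If $N=2$, then almost every $\theta\in\Omega$ also satisfies
\begin{equation}\label{annealed}
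\int_{1/4}^{1/2}\exp\Big(-\sum_{k=0}^{n-1}\psi(\xi\theta^k)\Big)d\xi\le e^{-\Lambda n+o(n)}.
\end{equation}
\end{lemma}

The proof occupies this section and the next. We treat the three cases separately, and set $M=2$ in case (b) and $M=4$ in case (c).

Fix $\eta>0$. It suffices to consider those $\theta\in\Omega\cap\D$ for which $\chi\ge\eta$ and, in cases (b) and (c), $\delta\ge(M-1)\kappa+2\eta$. Let $0<\ve\le\eta/10$, and let $\ell\ge1/\ve$ be any integer with $A\ell+2\le e^{\ve\ell}$. Consider the $\theta$ for which this $\ell$ is large enough in the assumed property. Up to a null set they form a countable union of compact sets $K$ of diameter at most $\ve$, on each of which~\eqref{prop} holds for $\psi^*$ with a fixed value $\rho^*$ of $\rho$ and a fixed lower bound for $n$. In case (a) there is no such condition on $K$.

We fix such a $K$. From now on $\chi,\kappa,c$ denote the values at its smallest element. Then $\chi\le\log\theta\le\chi+\ve$ on $K$, and the assumed instance of~\eqref{prop} holds on all of $K$ with this $c$ and with
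$$
\delta=(M-1)\kappa+\eta.
$$
Constants implied by $O(\cdot)$ depend only on $\Lambda$ and $\eta$. Constants denoted by $C$ may depend on everything fixed so far. The number $n$ is large, and $n$ and all endpoints of index intervals are multiples of $\ell$.\\

Set $\rho=\eta\ve/20$. Consider the sequences
$$
x=(P(j)\theta^j)_j\in V_{N-1}(\theta),\qquad\theta\in K,\quad|x|\le e^{\rho n},\quad|\tp x|\ge1/4,
$$
with parameter $z=(P,\theta)\in\R^N$. We divide them into \emph{classes}, according to the grid cube of side $e^{-3\rho n}$ containing $z$ and the integers
$$
\tau_j=\lceil\min\{\psi(x[j]),A\ell\}\rceil,\qquad0\le j<n/\ell.
$$
There are at most $e^{2\ve n}$ classes. For a class $E$ and $0<r\le A$ we set
$$
X^r(k,k')=\sum_{k\le j\ell<k'}\min\{\tau_j,r\ell\},\qquad X=X^A.
$$
The rounding increases these sums by at most $\ve(k'-k)$.

A \emph{cell of order $k$} is a nonempty set consisting of all $x\in E$ for which $(x_k,\dots,x_{k+N-1})$ lies in a given unit lattice cube. Let $h(k)$ be the logarithm of the number of cells of order $k$. Covering the parameters by cubes of side $e^{-2\rho n-(\chi+\ve)k}$, we see that
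\begin{equation}\label{triv}
h(k)\le N\chi k+O(\ve n).
\end{equation}

Inside a cell the family is essentially linear. For $x,x'\in E$ with parameters $z=(P,\theta)$ and $z'=(\tilde P,\tilde\theta)$, define $v(x')\in V_N(\theta)$ by
$$
v(x')_j=\big(\tilde P(j)-P(j)+(\tilde\theta-\theta)\theta^{-1}jP(j)\big)\theta^j.
$$
Since $|\tp x|\ge1/4$, we have $|z'-z|\le Ce^{\rho n}|v(x')|\le Cn^Ne^{\rho n}\theta^{-k}|S^kv(x')|$ for $k\le n$. By Taylor's formula,
$$
|x'_j-x_j-v(x')_j|\le Cn^Ne^{\rho n}\theta^j|z'-z|^2,\qquad0\le j\le2n.
$$
For $k\le j<k+N$ this is $o(|S^kv(x')|)$, because $|z'-z|\le Ce^{-3\rho n}$. Thus, if $x$ and $x'$ lie in the same cell of order $k$, then
\begin{equation}\label{cell}
|S^kv(x')|\le C,\qquad|z'-z|\le e^{2\rho n}\theta^{-k}.
\end{equation}
The Taylor remainder is then at most $e^{6\rho n}\theta^{j-2k}$, and so
\begin{equation}\label{lin}
x'_j=x_j+v(x')_j+o(1)\qquad\textrm{uniformly for }0\le j\le2k-\ve n+N.
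\end{equation}

We call a class \emph{large} if
\begin{equation}\label{large}
h(k)\ge\chi k-4\ve n\qquad\textrm{for all }k\le n.
\end{equation}
Lemma~\ref{boot} will be deduced from the following estimate.

\begin{lemma}\label{key}
Every large class satisfies $h(n)\le X(0,n)-\kappa n+O(\ve n)$.
\end{lemma}

\emph{Proof of Lemma~\ref{boot}:}~By~\eqref{cell}, the values of $\theta$ occurring in a class which is not large form a set of measure at most $e^{-3\ve n}$. By the Borel--Cantelli lemma, almost every $\theta\in K$ occurs only in large classes once $n$ is sufficiently large. For a large class, Lemma~\ref{key} and~\eqref{large} give $X(0,n)\ge cn-O(\ve n)$. This is~\eqref{prop} for $V_{N-1}$, with the cost $\psi$, the truncation level $A$ and the lower bound $(c-O(\ve))n$.

Now let $N=2$. By~\eqref{cell}, the parameters $(\xi,\theta)$ of a class have area at most $e^{h(n)-2\chi n+O(\ve n)}$. On this set the integrand in~\eqref{annealed} is at most $e^{-X(0,n)+\ve n}$. By Lemma~\ref{key}, its integral over the parameters of all large classes is at most $e^{-\Lambda n+O(\ve n)}$. Markov's inequality and the Borel--Cantelli lemma give~\eqref{annealed} for almost all $\theta\in K$, with $O(\ve n)$ in place of $o(n)$. Since $\psi\ge0$, the restriction to multiples of $\ell$ is immaterial. Letting $\ve\to0$ along a sequence proves Lemma~\ref{boot}.

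\section{Stretches of small cost}\label{small}

For the proof of Lemma~\ref{key} we need two bounds for the increments of $h$. The first is a direct consequence of Lemma~\ref{count}. The second applies to the stretches for which the first is too weak.

\begin{lemma}\label{transfer}
Let $\ell'$ be a fixed multiple of $\ell$, and let $\Psi:\T^{\ell'}\to[0,\infty)$ be continuous with $\int e^{-\Psi}\le e^{(\ve-N\chi)\ell'}$. Let $2\ve n\le k\le k'\le n$, and cut $[k,k')$ into consecutive pieces of length $\ell'$ and a shorter remainder. Assume that for each $x\in E$ the values of $\Psi$ on the complete pieces of $x$ add up to at most $B$. Then
$$
h(k')-h(k)\le B+O(\ve(k'-k))+C_\Psi.
$$
\end{lemma}

\begin{lemma}\label{zone}
In cases (b) and (c), assume that $b/M+2\ve n\le a\le b\le n$ and that
\begin{equation}\label{cheap}
X^c(k,b)\le\kappa(b-k)\qquad\textrm{for }a<k\le b.
\end{equation}
Then $h(b)-h(a)\le X^\Lambda(a,b)-X^c(a,b)+O(\ve(b-a))+C_0$.
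\end{lemma}

\emph{Proof of Lemma~\ref{transfer}:}~By~\eqref{cell} and~\eqref{lin}, $h$ increases by a bounded amount over an interval of bounded length, so we can ignore the remainder. After splitting the interval into a bounded number of parts, we may assume $k'-k\le\ve n$.

Fix a cell of order $k$ and an element $x$ of it. From each cell of order $k'$ which meets it, choose an element $x'$ of the intersection. By~\eqref{lin}, for a fixed positive proportion of these $x'$ the vectors $S^{k'}v(x')$ are $1$-separated. We apply Lemma~\ref{count} to the corresponding vectors $S^kv(x')$, with block length $\ell'$, with $y=S^kx$ and with $F=e^{-\Psi-(N+1)\ve\ell'}$. The error in~\eqref{lin} changes each value of $\Psi$ by $o(1)$. So the number of these vectors is at most $C\exp(B+O(\ve(k'-k)))$, which proves the lemma.\\

\emph{Proof of Lemma~\ref{zone}:}~Fix $0<\sigma\le\min\{1,\rho^*\}/2$ such that $(1-\sigma)\delta>(M-1)\kappa$. Let $a<k<b$, where $b-k$ exceeds a large constant. Let $L$ be the largest multiple of $\ell$ not exceeding $(b-k)/(M-1)$, and let $s$ be the largest multiple of $\ell$ not exceeding $\sigma L$. We will show that
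\begin{equation}\label{step}
h(k+s)-h(k)\le X^\Lambda(k,k+s)-X^c(k,k+s)+O(\ve s).
\end{equation}
Starting from $k=a+\ell$, repeated use of~\eqref{step} covers $[a,b)$ up to two intervals of bounded length, and this gives the lemma.

Fix a cell of order $k$ and an element $x$ of it. The assumption on $a$ implies $k+L\le2k-\ve n$, so~\eqref{lin} is available up to $k+L$. Suppose that the cell contains $J$ elements $x'$ for which the numbers $\tp S^{k+s}v(x')$ are $1$-separated. For two distinct such elements $x',x''$ we have
$$
|S^{k+s}(v(x')-v(x''))|\le Cs^N2^s\le e^{\rho^*(L-s)}.
$$
Thus~\eqref{prop} and~\eqref{lin} give
\begin{equation}\label{dist}
\sum_{k+s\le j\ell<k+L}\min\{\psi^*((x'-x'')[j]),c\ell\}\ge(\delta-o(1))(L-s).
\end{equation}
Now choose $x'$ and $x''$ independently and uniformly among the $J$ elements. The $j$-th term in~\eqref{dist} has mean at most $\min\{\tau_j,c\ell\}$. This is trivial if $\tau_j\ge c\ell$. Otherwise $\psi(x'[j])\le\tau_j$ for all $x'\in E$, and it follows from the assumption on $\psi^*$. By~\eqref{cheap} we conclude that
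$$
(1-1/J)(\delta-o(1))(1-\sigma)L\le X^c(k,b)\le(M-1)\kappa(L+\ell).
$$
By the choice of $\sigma$, this forces $J\le C$.

Since $\tp S^sw=\theta^s\tp w$, the numbers $\tp S^kv(x')$ for $x'$ in the cell can therefore be covered by $Cs^N$ intervals of length $\theta^{-s}s^{-N}$. For the $x'$ belonging to one of these intervals, we have
$$
x'_{k+j}=y_j+u_j+O(1/s)+o(1),\qquad0\le j\le s+N,
$$
where $y$ is a fixed sequence, $u\in V_{N-1}(\theta)$ and $|u|\le C$. We count the cells of order $k+s$ as in the proof of Lemma~\ref{transfer}, but now use Lemma~\ref{count} in dimension $N-1$, with the function
$$
\Psi=\min\{\psi,\Lambda\ell\}-\min\{\psi,c\ell\}
$$
on $\T^\ell$. It is nonnegative, and $\int e^{-\Psi}\le2e^{(c-\Lambda)\ell}\le e^{(\ve-(N-1)\chi)\ell}$. Its sum over the blocks of $x'$ in $[k,k+s)$ is at most $X^\Lambda(k,k+s)-X^c(k,k+s)$. For large $s$ and $n$, the errors $O(1/s)+o(1)$ and the factor $Cs^N$ are absorbed by $e^{O(\ve s)}$. This proves~\eqref{step}, and with it Lemma~\ref{zone}.\\

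\emph{Proof of Lemma~\ref{key}:}~On $\T^\ell$ we have
\begin{equation}\label{trunc}
\int e^{-\min\{\psi,A\ell\}}\le2e^{-\Lambda\ell}\le e^{(\ve-\Lambda)\ell}.
\end{equation}
In case (a) the lemma follows from Lemma~\ref{transfer} for $\Psi=\min\{\psi,A\ell\}-\kappa\ell$, together with~\eqref{triv} for the first $2\ve n$ indices.

In cases (b) and (c) we use a decomposition as in Riesz's rising sun lemma. Set $t_0=n$, and let $t_{i+1}$ be the largest $k<t_i$ with $X^c(k,t_i)>\kappa(t_i-k)$. We stop at the first $t=t_i$ for which $t_{i+1}$ does not exist or is less than $t_i/M+2\ve n$. This divides $[t,n)$ into intervals $[a,b)$, each of which satisfies the assumptions of Lemma~\ref{zone} as well as
\begin{equation}\label{dear}
X(a,b)\ge X^c(a,b)>\kappa(b-a).
\end{equation}
We first show that
\begin{equation}\label{upper}
h(n)-h(t)\le X(t,n)-\kappa(n-t)+O(\ve n).
\end{equation}

Let $r=\lceil1/\ve\rceil$. We choose multiples $\ell=L_0<L_1<\dots<L_r$ of $\ell$, independent of $n$ and $E$, as follows. Given $L_i$, set $\ell_i=rL_i$, and define on $\T^{\ell_i}$
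$$
\Psi_i(y)=\max\Big\{0,~\sum_{j<\ell_i/\ell}\min\{\psi(y[j]),A\ell\}-\kappa\ell_i\Big\}.
$$
By~\eqref{trunc} this function is admissible in Lemma~\ref{transfer}. We then take $L_{i+1}\ge(C_0+C_{\Psi_i}+\ell_i)/\ve$.

For some $i<r$, the intervals $[a,b)$ with length in $[L_i,L_{i+1})$ have total length at most $\ve n$. We call an interval long if its length is at least $L_{i+1}$. For a long interval, Lemma~\ref{zone} and~\eqref{dear} give
$$
h(b)-h(a)\le X(a,b)-\kappa(b-a)+O(\ve(b-a)).
$$
The rest of $[t,n)$ has at most $n/L_{i+1}+1$ components. To each of them we apply Lemma~\ref{transfer} with $\Psi_i$. The additive constants and the remainders contribute $O(\ve n)$ in total.

For a piece $Q$ of length $\ell_i$, let $Q'$ be the part of $Q$ covered by those intervals $[a,b)$ which are not contained in $Q$. By~\eqref{dear} we have $X(Q)\ge\kappa(\ell_i-|Q'|)$. So the value of $\Psi_i$ on $Q$ is at most $X(Q)-\kappa\ell_i+\kappa|Q'|$. Each $Q'$ meets at most two of the intervals, and neither is long. Hence $\sum_Q|Q'|\le2L_in/\ell_i+\ve n\le3\ve n$. Adding up, we obtain~\eqref{upper}.\\

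It remains to show that
\begin{equation}\label{lower}
h(t)\le X(0,t)-\kappa t+O(\ve n).
\end{equation}
If $t=O(\ve n)$, this follows from~\eqref{triv}. Otherwise let $u$ be the smallest multiple of $\ell$ which is at least $t/M+2\ve n$. By the definition of $t$, Lemma~\ref{zone} applies to $[u,t)$. In the rest of the proof we suppress terms $O(\ve n)$. Then $t=Mu$ and
\begin{equation}\label{last}
h(t)-h(u)\le X^\Lambda(u,t)-X^c(u,t)\le\frac{(N-1)\chi}cX^c(u,t).
\end{equation}
The second inequality holds block by block, since $\Lambda-c=(N-1)\chi$.

In case (c) we have $X^c(u,t)\le3\kappa u$, so the right-hand side of~\eqref{last} is at most $\chi u/2$. By~\eqref{large} and~\eqref{triv}, $4\chi u\le h(t)\le3\chi u+\chi u/2$. Hence $t=O(\ve n)$ after all.

In case (b) we have $c>\chi$, so~\eqref{large} and~\eqref{last} give
$$
h(u)\ge2\chi u-X^c(u,t).
$$
By the assumptions in (b), the function $\Psi=\frac12\min\{\psi,2\Lambda\ell\}+(2\chi-c)\ell$ is admissible in Lemma~\ref{transfer}. Therefore
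$$
2h(u)\le X(0,u)+(4\chi-2c)u.
$$
Subtracting, we get $h(u)\le X(0,u)-\kappa t+X^c(u,t)$. Adding the first inequality in~\eqref{last} gives~\eqref{lower}. This proves Lemma~\ref{key}.

\section{The cost of differences}\label{diff}

\begin{lemma}\label{dif}
Almost every $\theta$ with $\chi<\frac12\log2$ has property $P_2(\psi_2,\frac12(\log2-\chi),\delta)$, with $\delta=\min\{0.0398,\chi/4\}$ if $\chi<\chi_*$, and with some $\delta>\frac12\log2-\chi$ if $\chi\ge\chi_*$.
\end{lemma}

\emph{Proof of Lemma~\ref{dif}:}~First let $\chi\le0.303$, and set $q=\frac4\pi e^{6\chi}-\frac14$. By Lemma~\ref{pairs}, $\int e^{-q\psi_2}\le e^{-3\chi}$. We apply case (a) of Lemma~\ref{boot} with $N=3$ and $\psi=q'\psi_2$, for rational $q'>q$ and rational $\Lambda<3\chi$. This shows that $P_2(\psi_2,3\chi/q,\delta)$ holds almost everywhere for all $\delta<\chi/q$. Here
$$
3\chi/q\le3\chi e^{-6\chi}\le1/(2e)<\tfrac12(\log2-\chi).
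$$
For $\chi\le0.1$ we have $q<2.1$, and so $\chi/q>\chi/4$. For $\chi=0.303$ we have $q<7.6$. Thus $0.0398\,q<\chi$ at both endpoints of $[0.1,0.303]$, and by the convexity of $q$ on the whole interval. This proves the lemma for $\chi\le0.303$.\\

Now let $\chi\ge0.303$. By Lemma~\ref{pairs},
$$
\int e^{-32\psi_3}\le e^{-1.212}\qquad\textrm{and}\qquad\int e^{-8\psi_2}\le e^{-0.934}.
$$
We first use case (a) of Lemma~\ref{boot} with $N=4$, $\psi=32\psi_3$ and $\Lambda=1.212$. After division by $4$, it shows that almost everywhere
\begin{equation}\label{p3}
P_3(8\psi_3,0.303,\delta)\qquad\textrm{holds for all }\delta<0.303-3\chi/4.
\end{equation}
Next we use Lemma~\ref{boot} with $N=3$, $\psi=8\psi_2$, $\psi^*=8\psi_3$ and $\Lambda=0.934$. If $\kappa=0.934-3\chi\le0$, we are in case (a). Otherwise $\kappa\le0.025$, $c>0.311$ and $3\kappa<0.303-3\chi/4$, so by~\eqref{p3} we are in case (c). After division by $8$, we see that almost everywhere
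$$
P_2(\psi_2,0.117,\delta)\qquad\textrm{holds for all }\delta<(0.934-2\chi)/8.
$$
We have $0.117<\frac12(\log2-\chi)$. For $\chi\le\chi_*$ the bound for $\delta$ exceeds $0.04$. For $\chi\ge\chi_*$ it exceeds $\frac12\log2-\chi$, since this function equals $0.03972\ldots$ at $\chi_*$ and decreases faster. This proves Lemma~\ref{dif}.

\section{Proof of Theorem~\ref{th1}}\label{p1}

Let $p=2$ if $\chi\ge\chi_*$, and let $p$ be as in Lemma~\ref{calc} otherwise. We apply Lemma~\ref{boot} with
$$
N=2,\qquad\psi=p\psi_1,\qquad\psi^*=p\psi_2,\qquad\Lambda=\Lambda(p).
$$
Only countably many values of $p$ occur. We check that for almost every $\theta$ with $\kappa>0$, condition (b) holds.
\begin{itemize}
\item If $\chi\ge\chi_*$, then $\kappa=\log2-2\chi<\chi$, and $\int e^{-\psi/2}=2/\pi\le e^{-c}$ because $c=\log2-\chi<0.39$. The required property is given by Lemma~\ref{dif}.
\item If $\chi<\chi_*$, then $\kappa<\chi$ by~\eqref{c2}, and $\int e^{-\psi/2}\le e^{-c}$ by~\eqref{c3}. The required property follows from Lemma~\ref{dif}, \eqref{c1} and~\eqref{c2}.
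\end{itemize}
Thus for almost all $\theta$ we have~\eqref{annealed}, as well as $P_1(p\psi_1,A,\delta')$ for all $\delta'<\Lambda(p)-\chi$. In particular,
$$
Z_n(\theta,p)\le e^{-\Lambda(p)n+o(n)}\qquad\textrm{and}\qquad\max_{1/4\le\xi\le1/2}\prod_{k<n}|\cos\pi\xi\theta^k|^p\le e^{-(\Lambda(p)-\chi)n+o(n)}.
$$
By~\eqref{dimz} these two estimates give
$$
\chi\dim_S\nu_\lambda\ge\Lambda(p)+\frac{2-p}p(\Lambda(p)-\chi)=\chi+\frac2p(\Lambda(p)-\chi).
$$
For $\chi\ge\chi_*$ the right-hand side equals $\log2$. For $\chi<\chi_*$ it exceeds $\log2$ by~\eqref{c1}. This proves Theorem~\ref{th1}.

\section{Proof of Theorem~\ref{th2}}\label{p2}

Let $\theta\in\D$ with $\chi>\chi_*$, and let $0<\ve<1/2$. By Theorem~\ref{th1}, Lemma~\ref{sep} and~\eqref{dimz}, it suffices to show that
\begin{equation}\label{goal}
\limsup_{n\to\infty}n^{-1}\log\big(2^nZ_n(\theta,2)\big)\ge-2\ve.
\end{equation}
Fix a small $\beta>0$, depending only on $\theta$, such that $1/(4\beta)$ is an integer. Let $L$ be large and $\Theta=\theta^L$. Every $y\in\T^L$ has a unique representation
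$$
y_k=b_k+u\theta^k\quad(0\le k<L),\qquad0\le u<\beta,\quad b_0\in\beta\Z/\Z.
$$
Under Haar measure, $u,b_0,\dots,b_{L-1}$ are independent and uniformly distributed.

Let $\phi\ge0$ be a fixed Schwartz function with integral $1$ and compactly supported Fourier transform. Let $w$ be the convolution of $\Theta\phi(\Theta\,\cdot)$ with the indicator function of $[\beta/4,3\beta/4]$. Then $0\le w\le1$. For large $L$ we have $w\ge1/2$ on $[\beta/3,2\beta/3]$, and the integral of $w^2$ outside $[\beta/8,7\beta/8]$ is at most $4^{-L}$. Set
$$
g_b(u)=w(u)\prod_{k<L}\sqrt2\cos\pi(b_k+u\theta^k),\qquad R(b)=\frac1\beta\int_0^\beta g_b(u)^2\,du.
$$
We call $b$ \emph{bad} if $R(b)<e^{-\ve L}$, and \emph{good} otherwise.

\begin{lemma}\label{bad}
There is an $\alpha\in(0,\chi)$ such that, for arbitrarily large $L$, the probability that $b$ is bad is at most $2e^{-\alpha L}$.
\end{lemma}

\emph{Proof of Lemma~\ref{bad}:}~Fix $b_0$. As a function of any other single coordinate $b_k$, the number $R(b)$ is a positive multiple of $1+r\cos(2\pi b_k+\varphi)$ with $0\le r\le1$. So if $\Delta$ is the difference between $\log R$ and its mean over $b_k$, then the mean of $e^{|\Delta|/4}$ over $b_k$ is bounded by an absolute constant. By Jensen's inequality the same conditional bound holds for the martingale differences of $\log R$. The exponential Chebyshev inequality gives
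\begin{equation}\label{conc}
\p(|\log R-\E\log R|>\ve L/3)\le2e^{-\alpha L},
\end{equation}
with $\alpha\in(0,\chi)$ independent of $L$.

Let $F(y)=\min\{\prod_{k<\ell}2\cos^2\pi y_k,~\theta^\ell\}$ on $\T^\ell$. We have
$$
\int_0^12\cos^2\pi y\,\log(2\cos^2\pi y)\,dy=\log2-2\Lambda'(2)=\chi_*<\chi.
$$
So by the law of large numbers $\int F\ge1/2$ for large $\ell$. We fix such an $\ell$ with $2/\ell<\min\{\alpha,\ve/3\}$, and let $L$ be a multiple of $\ell$.

Define $R'\le R$ by replacing each block of $\ell$ factors $2\cos^2$ in $R$ by $F$. Then $\E R'\ge C^{-1}2^{-L/\ell}$. Lemma~\ref{count}, applied to $\theta^{-\ell}F$ with $N=1$ and averaged over the translates of $\Theta^{-1}\Z$, gives $R'\le Ce^{L/\ell}$ for every $b$. Hence $\p(R\ge e^{-L/\ell})\ge e^{-2L/\ell}$ for large $L$. Comparing this with~\eqref{conc}, we get $\E\log R\ge-2\ve L/3$. A second application of~\eqref{conc} proves Lemma~\ref{bad}.\\

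We call $\Theta^{-j}[i\beta,(i+1)\beta)$, $i\in\Z$, an interval of order $j$. Its \emph{children} are the intervals of order $j+1$ contained in it. When $\xi$ runs through an interval of order $j$, the point $y=(\xi\theta^{jL+k})_{k<L}$ has a fixed value of $b$, and $u$ runs through $[0,\beta)$. In terms of $u$, the children belong to a partition of $\R$ into intervals of length $\beta/\Theta$. Starting from $[1/4,1/4+\beta)$, we pass repeatedly to a random child, which is chosen with a probability $\varpi$ defined as follows.

Suppose that $b$ is good. Let $g_*$ be the step function which equals $\min|g_b|$ on each interval of the partition. The function $g_b$ has exponential type at most $C\Theta$, with $C$ independent of $\beta$. So for small $\beta$, Bernstein's inequality gives
$$
\big\||g_b|-g_*\big\|_{L^2(\R)}\le\frac\beta\Theta\|g_b'\|_{L^2(\R)}\le\frac12\|g_b\|_{L^2(\R)}.
$$
The intervals which are not children contribute at most $2^{-L}$ to $\int g_*^2$. Hence the values of $g_*^2$ on the children add up to at least $\Theta R(b)/5$. We take $\varpi$ proportional to $g_*^2$. Then throughout the chosen child
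\begin{equation}\label{good}
\Theta\varpi\le5g_b(u)^2/R(b)\qquad\textrm{and}\qquad\prod_{k<L}2\cos^2\pi y_k\ge\tfrac15e^{-\ve L}\,\Theta\varpi.
\end{equation}

Suppose that $b$ is bad. We discard the children on which $\|y_k-1/2\|<\beta^2/L$ somewhere, for some $k$. Their number is at most
$$
\sum_{k<L}(\beta\theta^k+2)\Big(\frac{2\beta\Theta}{L\theta^k}+2\Big)\le C\beta\Theta+4L,
$$
again with $C$ independent of $\beta$. So at least $\Theta/2$ children remain, and we choose one of them uniformly. For large $L$ we have, throughout the chosen child,
\begin{equation}\label{notgood}
\Theta\varpi\le2\qquad\textrm{and}\qquad\prod_{k<L}2\cos^2\pi y_k\ge L^{-3L}\,\Theta\varpi.
\end{equation}

Let $B_m$ be the number of bad steps among the first $m$. Define $\Phi(y)=\min\{5g_b(u)^2/R(b),\Theta\}$ if $b$ is good, and $\Phi(y)=2e^{\alpha L}$ if $b$ is bad. This function is Riemann integrable, since $R$ is a trigonometric polynomial for each $b_0$. Moreover $\Phi\le2\Theta$, and $\int\Phi\le9$ for $L$ as in Lemma~\ref{bad}.

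We apply Lemma~\ref{count} with $N=1$, block length $L$ and $F=\Phi/(9\Theta)$ to the left endpoints of the intervals of order $m$. By the first inequalities in~\eqref{good} and~\eqref{notgood}, this gives
$$
\E e^{\alpha LB_m}\le C(9e)^m.
$$
So for large $m$ we have $B_m\le4m/(\alpha L)$ with probability at least $1/2$. We integrate over the corresponding intervals of order $m$, each of which has length $\beta\Theta^{-m}$. The second inequalities in~\eqref{good} and~\eqref{notgood} give
$$
2^{mL}Z_{mL}(\theta,2)\ge\frac\beta2\Big(\frac15e^{-\ve L}L^{-12/\alpha}\Big)^m\ge\frac\beta2e^{-2\ve mL},
$$
provided $L$ is sufficiently large. This proves~\eqref{goal}, and with it Theorem~\ref{th2}.

\end{document}
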